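\documentclass[12pt,oneside]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\Q{\mathbb Q}
\def\X{\mathcal X}
\def\G{\mathcal G}
\def\Id{\mathrm{Id}}
\def\diag{\operatorname{diag}}
\def\e{\varepsilon}
\def\la{\lambda}
\def\a{\alpha}
\def\b{\beta}

\begin{document}

\title[Failure of periodic data rigidity]
{Failure of periodic data rigidity for Anosov diffeomorphisms with irreducible linear part}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the question whether periodic data determine the smooth conjugacy class of an Anosov diffeomorphism of $\T^d$ with irreducible linear part. We show that there are counterexamples of every finite smoothness.

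For $d\ge 3$ and $1<r<d-1$ we construct a $C^\infty$ Anosov diffeomorphism $f$ with irreducible linear part and a $C^r$ perturbation $g$ which has the same periodic data but is not $C^1$, or even bi-Lipschitz, conjugate to $f$. This gives $C^{1+\text{H\"older}}$ counterexamples on $\T^3$ and $C^2$ counterexamples on $\T^4$. For $d>4r^2-2r$ both maps can be chosen volume-preserving.

We also prove that for $1<r<d-1$ no Borel invariant with values in a separable metric space classifies these diffeomorphisms up to $C^1$ conjugacy. For $r\ge d-1$ we show that a $C^1$ conjugacy need not have more than $r/(d-1)$ derivatives.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction and results}

\subsection{Introduction}
Every Anosov diffeomorphism of $\T^d$ is homotopic to a hyperbolic automorphism $L$, called its {\em linear part}. By theorems of Franks and Manning \cite{F,M} it is topologically conjugate to $L$. Thus any two Anosov diffeomorphisms $f$ and $g$ with the same linear part are related by a homeomorphism $h$ with
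$$
h\circ f=g\circ h.
$$
We say that $f$ and $g$ have {\em the same periodic data} with respect to $h$ if for every periodic point $p=f^np$ there is $C(p)\in GL(d,\R)$ such that
$$
D_{h(p)}g^n=C(p)\circ D_pf^n\circ C(p)^{-1}.
$$
This holds whenever $h$ is a $C^1$ diffeomorphism. The periodic data rigidity problem asks whether the converse is true and, if it is, how smooth $h$ must be; see \cite[Question 1]{G}.

On $\T^2$ the problem was solved by de la Llave, Marco, and Moriy\'on: two $C^r$ Anosov diffeomorphisms, $r>1$, with the same periodic data are $C^{r-\e}$ conjugate for every $\e>0$ \cite{LM,L}. On $\T^4$ de la Llave found counterexamples near a product of two automorphisms of $\T^2$ \cite{L}. Further counterexamples are discussed in \cite{G,D}. All of them rely on an invariant subtorus of $L$: the conjugacy translates each coset of the subtorus by a vector which depends on the coset in a non-smooth way. The standard way to exclude this is to assume that $L$ is {\em irreducible}, that is, its characteristic polynomial is irreducible over $\Q$.

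Under this assumption there are many positive results. Suppose first that one of the two maps is $L$ itself. If no three eigenvalues of $L$ have the same modulus, rigidity was proved locally by Gogolev, Kalinin, and Sadovskaya \cite{GKS} and globally by DeWitt and Gogolev \cite{DG}. Kalinin and Sadovskaya \cite{KS} obtained global results for $C^{1+\text{H\"older}}$ diffeomorphisms and weakly irreducible $L$. Wang \cite{W} then proved global rigidity of every irreducible $L$ among $C^2$ diffeomorphisms, in all dimensions. When both maps are nonlinear, rigidity was established in various settings near an automorphism by Gogolev and Guysinsky \cite{GG}, Gogolev \cite{G}, Gogolev and Rodriguez Hertz \cite{GRH}, and Marshall Reber and Pavez-Molina \cite{MP}. Some maps with almost constant periodic data were treated in \cite{DG}.

These results suggest that any two Anosov diffeomorphisms with the same irreducible linear part and the same periodic data should be $C^1$ conjugate. To our knowledge, no counterexample has appeared in any class $C^r$ with $r>1$. We give counterexamples for every finite $r$ in Section \ref{counter sec}, and we state further consequences of the construction in Section \ref{appl sec}. For non-integer $r$, the notation $C^r$ refers to the usual H\"older class.

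\subsection{Counterexamples with irreducible linear part}\label{counter sec}

Our main result is the following.

\begin{theorem}\label{main}
Let $d\ge 3$ and $1<r<d-1$. Then there exist an irreducible hyperbolic automorphism $L$ of $\T^d$, a $C^\infty$ Anosov diffeomorphism $f$, and a $C^r$ Anosov diffeomorphism $g$, both with linear part $L$, such that
\begin{itemize}
\item[{\bf (i)}] $f$ and $g$ have the same periodic data with respect to a conjugacy $h$;
\item[{\bf (ii)}] no conjugacy between $f$ and $g$ is bi-Lipschitz, and in particular none is a $C^1$ diffeomorphism.
\end{itemize}
The diffeomorphism $g$ can be taken arbitrarily $C^r$ close to $f$. Moreover, for any given $\b$ with $\frac{r}{d-1}<\b<1$, the example can be chosen so that $h$ is not $\b$-H\"older.
\end{theorem}

Thus periodic data rigidity fails on $\T^3$ in every class $C^{1+\a}$ with $0<\a<1$, and on $\T^4$ in the class $C^2$. No finite smoothness assumption makes it true in all dimensions. Preservation of volume does not help either.

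\begin{theorem}\label{volume}
Let $r>1$ and $d>4r^2-2r$. Then there exist $L$, $f$, and $g$ as in Theorem \ref{main}, satisfying (i) and (ii), such that $f$ and $g$ preserve the standard volume.
\end{theorem}

\begin{remark}
In our examples $L$ has simple positive eigenvalues. Hence $L$ itself is periodic data rigid among $C^{1+\text{H\"older}}$ diffeomorphisms by \cite[Corollary 1.10]{KS}. The diffeomorphism $f$ coincides with $L$ outside a small ball and is joined to $L$ by a path of Anosov diffeomorphisms. So rigidity of an automorphism does not pass even to its connected component in the space of Anosov diffeomorphisms.
\end{remark}

\subsection{Applications to classification and to regularity of conjugacy}\label{appl sec}

When periodic data fail to be a complete invariant, one may try to supplement them. DeWitt did this for automorphisms of $\T^4$ with a Jordan block \cite{D}. The next theorem shows that in our setting no countable list of Borel numerical invariants is enough.

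\begin{theorem}\label{borel}
Let $d\ge 3$ and $1<r<d-1$. Let $I$ be a Borel map from the space of $C^r$ Anosov diffeomorphisms of $\T^d$ to a separable metric space such that $I(SgS^{-1})=I(g)$ for all $g$ and all $C^\infty$ diffeomorphisms $S$. Then there is an uncountable family of $C^r$ Anosov diffeomorphisms with the same irreducible linear part, the same periodic data, and the same value of $I$, no two of which are bi-Lipschitz conjugate.
\end{theorem}

For $r\ge d-1$ the construction addresses the second half of the rigidity problem. A $C^1$ conjugacy between a $C^\infty$ diffeomorphism and an irreducible hyperbolic automorphism is $C^\infty$ by \cite{KSW}. On $\T^2$ a $C^1$ conjugacy between $C^r$ Anosov diffeomorphisms is $C^{r-\e}$. In higher dimensions the number of derivatives can drop by the factor $d-1$.

\begin{theorem}\label{bootstrap}
Let $d\ge 3$, $r\ge d-1$, and $\b>\frac r{d-1}$. Then there exist a $C^\infty$ Anosov diffeomorphism $f$ of $\T^d$ with irreducible linear part and a $C^r$ Anosov diffeomorphism $g$, arbitrarily $C^r$ close to $f$, which are conjugate by a $C^{r/(d-1)}$ diffeomorphism but not by any $C^\b$ diffeomorphism.
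\end{theorem}

Our method does not decide whether equal periodic data imply $C^1$ conjugacy when $r\ge d-1$. In particular, it gives no counterexample in which both maps are $C^\infty$.

All four theorems are deduced by Baire category arguments from the following proposition. It says that small perturbations of $f$ within its smooth conjugacy class can require arbitrarily large conjugacies.

\begin{proposition}\label{key}
Let $d\ge 3$, $r>1$, and let $\b>0$ be a non-integer. Assume one of the following:
\begin{itemize}
\item[{\bf (a)}] $\b>\frac r{d-1}$;
\item[{\bf (b)}] $d>4r^2-2r$, and $\b<1$ is sufficiently close to $1$.
\end{itemize}
Then there exist a $C^\infty$ Anosov diffeomorphism $f$ of $\T^d$ with irreducible linear part and a sequence of $C^\infty$ diffeomorphisms $S_N$ such that, as $N\to\infty$,
\begin{itemize}
\item[{\bf (i)}] $S_N\circ f\circ S_N^{-1}\to f$ in $C^r$;
\item[{\bf (ii)}] $S_N\to \Id$ uniformly, and also in $C^{r/(d-1)}$ if $r\ge d-1$;
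\item[{\bf (iii)}] $\|S_N-\Id\|_{C^\b}\to\infty$.
\end{itemize}
In case (b), $f$ and all $S_N$ preserve the standard volume.
\end{proposition}

We outline the construction. The automorphism $L$ has a very weakly expanding direction $t$ and a strongly expanding direction $y$. We modify it near the origin so that there $t$ becomes by far the stronger one, while the action on $y$ stays linear. We take a $C^r$ small shear in the $t$ direction which varies rapidly in $y$, and we push it forward by $f$. At first a part of its support stays near the origin, and the shear is amplified until its $C^\b$ norm is large. Afterwards its amplitude grows slowly while its variation in $y$ is stretched out, and after $N$ iterates it is $C^r$ small again. The composition $S_N$ of the intermediate shears changes $f$ only by the first and the last ones.

Since $L$ is irreducible, the support of the shear becomes a long thin tube which spreads over the torus and keeps returning to the origin. The main step, Lemma \ref{box}, is to place the tube so that it does not meet its own iterates and none of its points is strongly amplified a second time. This replaces the invariant subtori of the earlier examples.

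The idea of shearing a weak direction as a function of a strong one is de la Llave's \cite{L}. Passing to limits of smooth conjugates is the method of Anosov and Katok \cite{AK}. Exponentially small perturbations along an orbit segment on which two directions exchange their roles were used by Bocker and Viana \cite{BV} to produce discontinuity of Lyapunov exponents of cocycles.

In Section \ref{base} we construct $L$ and $f$. In Section \ref{key proof} we construct $S_N$ and prove Proposition \ref{key}. In Section \ref{theorems proof} we prove Theorems \ref{main}, \ref{volume}, \ref{borel}, and \ref{bootstrap}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The automorphism and the diffeomorphism}\label{base}

In this section and the next we fix $d$, $r$, and $\b$ as in Proposition \ref{key} and treat cases (a) and (b) together. We put $s=d-2$ and write points of $\R^d$ as
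$$
x=(t,y,z),\qquad t,y\in\R,\quad z=(z_1,\dots,z_s)\in\R^s.
$$
We denote by $e_1$ the unit vector in the $t$ direction and by $E$ the hyperplane $\{y=0\}$. We use the maximum norm $|\cdot|$ on $\R^d$ and the corresponding operator norms.

\subsection{Choice of constants}
In case (a) we have $r/s<\b(1+1/s)$. We take $0<\delta<1$ so small that $r/s<\b(1+1/s-\delta)$, and we set $R=r/\delta$ and $R'=0$. In case (b) we set $\delta=1/2$ and $R=R'=2r$. In both cases
$$
R\delta=r,\qquad\text{and}\qquad \sigma_0=\frac{1+R'}{s}\quad\text{satisfies}\quad r\sigma_0<\b(1+\sigma_0-\delta).
$$
Indeed, in case (b) the last inequality with $\b=1$ is equivalent to $d>4r^2-2r$, and so it holds for $\b$ close to $1$. We now fix $\sigma>\sigma_0$ and $\a$ such that
\begin{equation}\label{alpha}
r\sigma<\a<\b(1+\sigma-\delta).
\end{equation}
Then we fix $0<\eta<1$ and $\e>0$ so small that
\begin{equation}\label{eps}
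2\e<\eta,\qquad 2\e<\sigma-\sigma_0,\qquad\text{and}\qquad \a':=\a-R\eta-2\e>r\sigma.
\end{equation}

\subsection{The automorphism}

\begin{lemma}\label{aut}
There exist a lattice $\Gamma\subset\R^d$ with $|\gamma|\ge 1$ for all nonzero $\gamma\in\Gamma$ and a matrix
$$
L=\diag(\kappa,\la,\nu_1,\dots,\nu_s),\qquad L\Gamma=\Gamma,
$$
which defines an irreducible automorphism of $\R^d/\Gamma$ and satisfies
\begin{equation}\label{spectrum}
1<\kappa<\la^\e,\qquad \la^{-1/s-\e}<\nu_j<1,\qquad \la^\e\ge 20.
\end{equation}
\end{lemma}

\begin{proof}
Let $K$ be a totally real number field of degree $d$, and let $\Gamma$ be the image of its ring of integers under the $d$ real embeddings. The product of the coordinates of a nonzero $\gamma\in\Gamma$ is a nonzero integer, so $|\gamma|\ge 1$. Multiplication by a unit of $K$ preserves $\Gamma$ and is given by the diagonal matrix of its conjugates.

By Dirichlet's unit theorem, the vectors of logarithms of the moduli of these conjugates form a lattice of full rank in the hyperplane $\{\ell_1+\dots+\ell_d=0\}$. Consider the points of this hyperplane with pairwise distinct coordinates such that
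$$
0<\ell_1<\e\,\ell_2\qquad\text{and}\qquad -(1/s+\e)\,\ell_2<\ell_j<0\quad\text{for } j\ge3.
$$
They form an open cone. It is nonempty, since the inequalities hold for $\ell_1=\e/2$, $\ell_2=1$, and $\ell_j=-(1+\e/2)/s$. Hence the cone contains the vector of some unit. A large even power of this unit gives a matrix $L$ satisfying \eqref{spectrum}. The $d$ conjugates of this power are distinct, so the characteristic polynomial of $L$ is its minimal polynomial over $\Q$ and is irreducible.
\end{proof}

We identify $\T^d$ with $\R^d/\Gamma$ and use the same letters for maps of $\T^d$ and for their lifts. We note that $\la\ge 400$, since $\e<1/2$. We set
$$
\mu=\kappa\la^R\qquad\text{and}\qquad B=[-1/\la,\,1/\la]^d+\Gamma.
$$

\subsection{The diffeomorphism}

\begin{lemma}\label{diffeo}
There exist $0<\rho_0\le 1/\la$ and a $C^\infty$ Anosov diffeomorphism $f$ with linear part $L$, volume-preserving in case (b), with the following properties.
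\begin{itemize}
\item[{\bf (i)}] The $y$ coordinate of $f(t,y,z)$ is $\la y$. In particular, $Df$ preserves $E$.
\item[{\bf (ii)}] $f(t,y,0)=(\mu t,\la y,0)$ whenever $|t|,|y|\le\rho_0$.
\item[{\bf (iii)}] $\|D_xf|_E\|\le 2\mu$ and $\|D_xf^{-1}\|\le\la^\sigma$ for all $x$, and $\|D_xf|_E\|=\kappa$ for $x\notin B$.
\item[{\bf (iv)}] There is a function $\chi:\R^d\to E$ with $|\chi|\le 1/\la$ such that
$$
f^i(x)=L^i(x+\chi(x))-\chi(f^ix)\qquad\text{for all } x\in\R^d \text{ and } i\ge0.
$$
\end{itemize}
\end{lemma}

\begin{proof}
We fix a smooth function $\theta_0:\R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For small $0<\rho\le 1/\la$ and $0<\e'<1$ we set
$$
\theta(x)=\theta_0\big(\e'\log(\|x\|_2/\rho)\big),
$$
where $\|x\|_2$ is the Euclidean norm. Then $\theta=1$ near the origin, $\theta=0$ for $\|x\|_2\ge\rho$, and
\begin{equation}\label{cutoff}
|x|\,\|D\theta(x)\|+|x|^2\,\|D^2\theta(x)\|=O(\e').
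\end{equation}
Let $Q=\log\la\cdot\diag(R,0,-R'/s,\dots,-R'/s)$. In case (a) we take the vector field $V(x)=\theta(x)Qx$. In case (b) we take the divergence-free vector field
$$
V=\frac{R\log\la}{s}\,\sum_{j=1}^s\left(\frac{\partial(\theta\, t z_j)}{\partial z_j}\,\frac{\partial}{\partial t}-\frac{\partial(\theta\, t z_j)}{\partial t}\,\frac{\partial}{\partial z_j}\right).
$$
In both cases $V$ takes values in $E$, equals $Qx$ near the origin, and vanishes for $\|x\|_2\ge\rho$. By \eqref{cutoff} it satisfies $DV=\theta Q+O(\e')$. We extend $V$ to be $\Gamma$-periodic, denote its flow by $\Phi^u$, and define
$$
f=L\circ\Phi^1.
$$
Then (i) is clear, and $f$ preserves volume in case (b). Near the origin $f$ is the linear map $Le^Q$, which gives (ii) for a small $\rho_0$.

The variational equation for the flow gives
$$
D_xf=L\,e^{c(x)Q}+O(\e')\qquad\text{with } 0\le c(x)\le1.
$$
The matrix $Le^{cQ}$ is diagonal. Its first entry is in $[\kappa,\mu]$, the second is $\la$, and the others are in $[\la^{-\sigma_0-\e},\,\max_j\nu_j]$. Hence for small $\e'$ the map $f$ is Anosov by the cone criterion \cite[Corollary 6.4.8]{KH}, and so is $L\circ\Phi^u$ for each $0\le u\le 1$. Also, $\|Df|_E\|\le2\mu$ and, by \eqref{spectrum} and \eqref{eps},
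$$
\|Df^{-1}\|\le 2\la^{\sigma_0+\e}\le\la^\sigma.
$$
Outside $B$ we have $Df=L$. This proves (iii).

To prove (iv) we write $f=L+\psi$. The function $\psi=(\psi_t,0,\psi_z)$ is periodic, and $|\psi|\le2\la\rho$. With $A=\diag(\nu_1,\dots,\nu_s)$ we define $\chi=(\chi_t,0,\chi_z)$ by
$$
\chi_t=\sum_{n\ge0}\kappa^{-n-1}\,\psi_t\circ f^n\qquad\text{and}\qquad \chi_z=-\sum_{n\ge1}A^{n-1}\,\psi_z\circ f^{-n}.
$$
Then $\psi+\chi\circ f=L\chi$, that is, $(\Id+\chi)\circ f=L\circ(\Id+\chi)$. Iterating gives the formula in (iv). Finally, $|\chi|\le C\rho$ with $C$ depending only on $L$, so $|\chi|\le1/\la$ if $\rho$ is small.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Proposition \ref{key}}\label{key proof}

The diffeomorphism $f$ is now fixed. Below, $N$ is a large integer, and $c$, $C$, $C_k$ denote positive constants independent of $N$. We set
\begin{equation}\label{scales}
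m=\lceil\delta N\rceil,\qquad \omega=\la^{-(1+\sigma)N},\qquad a=\la^{-\a N}\mu^{-m}.
\end{equation}
Here $m$ is the duration of the amplification, and $\omega$ and $a$ are the width and the amplitude of the initial shear. We take $N$ large enough that $m<N$, $\la^N\omega\le\rho_0/4$, and $\la^{-\a N}\le\rho_0$.

\subsection{Choice of the support}
For $v$ in the interval $J=[\rho_0/4,\,\rho_0/2]$ we consider the box
$$
D(v)=\{\,(t,y,z):\ |t|\le\rho_0,\ \ |y-\la^{-m}v|\le\omega,\ \ |z|\le\rho_0\,\}\subset\R^d.
$$
It is contained in $[-\rho_0,\rho_0]^d$, and so it projects injectively to $\T^d$.

\begin{lemma}\label{box}
For every sufficiently large $N$ there exists $v\in J$ such that the box $D=D(v)$ has the following properties.
\begin{itemize}
\item[{\bf (i)}] The projections of $D, fD,\dots,f^ND$ to $\T^d$ are pairwise disjoint.
\item[{\bf (ii)}] For every $x\in D$ there are at most $m+\eta N$ integers $0\le i<N$ with $f^ix\in B$.
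\end{itemize}
\end{lemma}

\begin{proof}
We show that each property fails only on a set of $v$ whose Lebesgue measure tends to $0$ as $N\to\infty$. This suffices since $J$ does not depend on $N$.

First we approximate all orbits from $D(v)$ by a small number of linear orbits. Let $T_N$ be the set of integer multiples of $\kappa^{-N}\la^{-1}$ in $[-1,1]$. It has at most $3\la\kappa^N$ elements. For $x=(t,y,z)\in D(v)$ we have $x+\chi(x)=(t',y,z')$ with $|t'|,|z'|\le2/\la$. We choose $\tau\in T_N$ with $|\tau-t'|\le\kappa^{-N}\la^{-1}$. Since $\la^N\omega\le1/\la$, Lemma \ref{diffeo}(iv) gives
\begin{equation}\label{shadow}
\big|\,f^ix-(\kappa^i\tau,\ \la^{i-m}v,\ 0)\,\big|\le 3/\la\qquad\text{for } 0\le i\le N.
\end{equation}

\vskip.1cm
{\it Property (i).} If it fails, then $f^ix=x'+\gamma$ for some $x,x'\in D(v)$, $1\le i\le N$, and $\gamma=(\gamma_t,\gamma_y,\gamma_z)\in\Gamma$. Let $y$ and $y'$ be the $y$ coordinates of $x$ and $x'$. Then $\gamma_y=\la^iy-y'$, and using \eqref{shadow} we get
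$$
|\gamma_t|\le2\kappa^N,\qquad |\gamma_y|\le\la^{N-m},\qquad |\gamma_z|\le1.
$$
There are at most $C\kappa^N\la^{N-m}$ such lattice vectors. Since $y$ and $y'$ are within $\omega$ of $\la^{-m}v$, we also have
$$
\left|\,v-\frac{\la^m\gamma_y}{\la^i-1}\,\right|\le\frac{\la^i+1}{\la^i-1}\,\la^m\omega\le2\la^m\omega.
$$
Summing over $i$ and $\gamma$, we see that (i) fails on a set of measure at most
$$
CN\kappa^N\la^N\omega\le CN\la^{(\e-\sigma)N}.
$$
This tends to $0$, as $\e<\sigma$ by \eqref{eps}.

\vskip.1cm
{\it Property (ii).} For $\tau\in T_N$ and $j\ge0$ let
$$
Y_j(\tau)=\{\,v\in\R:\ (\kappa^{m+j}\tau,\ \la^jv,\ 0)\in[-4/\la,\,4/\la]^d+\Gamma\,\}.
$$
This set is the union of the intervals $|v-\la^{-j}\gamma_y|\le4\la^{-j-1}$ over all $\gamma\in\Gamma$ with $|\gamma_t-\kappa^{m+j}\tau|\le4/\la$ and $|\gamma_z|\le4/\la$. Two such vectors $\gamma$ differ by less than $1$ in the $t$ and $z$ coordinates. By Lemma \ref{aut} they must differ by at least $1$ in the $y$ coordinate. Thus $Y_j(\tau)$ consists of intervals of length $8\la^{-j-1}$ whose centers are at least $\la^{-j}$ apart.

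It follows that $J$ meets at most $3\la^j$ intervals of $Y_j(\tau)$. For $j'>j$, the number of intervals of $Y_{j'}(\tau)$ that meet a given interval of $Y_j(\tau)$ is at most
$$
(8\la^{-j-1}+8\la^{-j'-1})\,\la^{j'}+1\le10\,\la^{j'-j-1}.
$$
Hence for any $0\le j_1<\dots<j_k$ the measure of $J\cap Y_{j_1}(\tau)\cap\dots\cap Y_{j_k}(\tau)$ is at most
\begin{equation}\label{measure}
3\la^{j_1}\cdot\prod_{l=1}^{k-1}\big(10\,\la^{j_{l+1}-j_l-1}\big)\cdot8\la^{-j_k-1}\le3\,(10/\la)^k.
\end{equation}

Suppose that (ii) fails for $v$. Then some $x\in D(v)$ has $f^ix\in B$ for at least $k=\lceil\eta N\rceil$ integers $i$ in $[m,N)$. By \eqref{shadow}, there is $\tau\in T_N$ such that $v\in Y_{i-m}(\tau)$ for each of these $i$. There are at most $2^N$ sets of $k$ such integers. So by \eqref{measure} property (ii) fails on a set of measure at most
$$
3\la\kappa^N\cdot2^N\cdot3\,(10/\la)^{\eta N}\le9\la\,(20\,\kappa\,\la^{-\eta})^N\le9\la\cdot\la^{(2\e-\eta)N},
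$$
where we used \eqref{spectrum}. This tends to $0$ by \eqref{eps}.
\end{proof}

\subsection{The shear and its iterates}
We fix a smooth function $b:\R\to[0,1]$ supported in $[-1,1]$ with $b(0)=1$. We also fix a smooth divergence-free vector field $\zeta(t,z)$ on $E$, supported in $\{|t|,|z|\le\rho_0\}$ and equal to $e_1$ near the origin. For example, take $\zeta=(\partial_{z_1}H)\,\partial_t-(\partial_tH)\,\partial_{z_1}$, where $H$ is the product of $z_1$ and a cutoff function. We regard $\zeta$ as a function on $\R^d$ which does not depend on $y$.

With $v$ and $D$ given by Lemma \ref{box}, we define
$$
\xi_0(t,y,z)=a\,b\!\left(\frac{y-\la^{-m}v}{\omega}\right)\zeta(t,z)\qquad\text{and}\qquad \xi_i=(f^i)_*\,\xi_0,\quad 0\le i\le N.
$$
The vector field $\xi_i$ is supported in $f^iD$, which projects injectively to $\T^d$. So we can view $\xi_i$ as a vector field on $\T^d$ with the same $C^k$ norms. The field $\xi_0$ is divergence-free, and in case (b) so are all $\xi_i$.

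\begin{lemma}\label{norms}
For every real $p\ge0$ there is a constant $C$ such that
$$
\|\xi_0\|_{C^p}\le C\,a\,\omega^{-p}\qquad\text{and}\qquad
\|\xi_i\|_{C^p}\le C\,N^{p}\,\la^{-\a'N}\,(\la^i\omega)^{-p}\quad\text{for } 0\le i\le N.
$$
\end{lemma}

\begin{proof}
By the interpolation inequality
$$
\|w\|_{C^{k+u}}\le C\,\|w\|_{C^k}^{1-u}\,\|w\|_{C^{k+1}}^{u},\qquad 0<u<1,
$$
it suffices to consider integer $p=k$. The first estimate is then clear from the definition of $\xi_0$.

We claim that for all $k\ge1$ and $j\ge0$,
\begin{equation}\label{inverse}
\|D^kf^{-j}\|\le C_k\,\la^{\sigma kj}.
\end{equation}
For $k=1$ this follows from Lemma \ref{diffeo}(iii). For $k\ge2$ we differentiate $f^{-j-1}=f^{-1}\circ f^{-j}$ and use \eqref{inverse} for lower orders to get
$$
\|D^kf^{-j-1}\|\le\la^\sigma\|D^kf^{-j}\|+C\la^{\sigma kj}.
$$
Since $\la^{\sigma k}>\la^\sigma$, this yields \eqref{inverse}.

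Let $M(x)=D_xf|_E$. By Lemma \ref{diffeo}(i),
\begin{equation}\label{formula}
\xi_i(x)=a\,b\!\left(\frac{\la^{-i}y-\la^{-m}v}{\omega}\right)M(f^{-1}x)\,M(f^{-2}x)\cdots M(f^{-i}x)\,\zeta(f^{-i}x).
\end{equation}
Since $i\le N$, we have $\la^{\sigma N}\le(\la^i\omega)^{-1}$ by \eqref{scales}. The functions $M$ and $\zeta$ have bounded derivatives of all orders. So by \eqref{inverse} and the chain rule, each of the $i+2$ non-constant factors in \eqref{formula} has derivatives of order $l$ bounded by $C_l(\la^i\omega)^{-l}$.

Now let $x\in f^iD$. By Lemma \ref{diffeo}(iii) and Lemma \ref{box}(ii), all of the norms $\|M(f^{-j}x)\|$, $1\le j\le i$, are at most $2\mu=2\kappa\la^R$, and all but at most $m+\eta N$ of them equal $\kappa$. Hence the product of any subcollection of these norms is at most
$$
\Pi=(2\kappa)^N\la^{R(m+\eta N)}.
$$
The Leibniz rule writes a derivative of order $k$ of \eqref{formula} as a sum of at most $(N+2)^k$ terms, and at most $k$ factors are differentiated in each term. Therefore
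$$
\|\xi_i\|_{C^k}\le C_k\,N^k\,a\,\Pi\,(\la^i\omega)^{-k}.
$$
Finally, $\mu\ge\la^R$ and $2\kappa\le\la^{2\e}$, so
$$
a\,\Pi\le\la^{-\a N}\,\la^{2\e N}\,\la^{R\eta N}=\la^{-\a'N}.\qedhere
$$
\end{proof}

\subsection{The conjugacies}
We write $\exp w$ for the time-one map of a vector field $w$ and define
$$
S_N=\exp(\xi_0+\xi_1+\dots+\xi_{N-1}).
$$
This is a $C^\infty$ diffeomorphism of $\T^d$, and it preserves volume in case (b).

We will use the standard fact that if $p=0$ or $p\ge1$, and smooth vector fields $w$ tend to $0$ in $C^p$, then $\exp w\to\Id$ in $C^p$. It follows from the integral equation for the flow, because $\|w\circ(\Id+u)\|_{C^p}\le C\|w\|_{C^p}$ as long as $\|u\|_{C^p}\le1$.

\vskip.1cm
{\it Proof of (i).} We have $f\circ S_N\circ f^{-1}=\exp(\xi_1+\dots+\xi_N)$. By Lemma \ref{box}(i) the fields $\xi_0,\dots,\xi_N$ have disjoint supports in $\T^d$, so their flows commute. Hence
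$$
S_N\circ f\circ S_N^{-1}=S_N\circ(f\circ S_N\circ f^{-1})^{-1}\circ f=\exp(\xi_0-\xi_N)\circ f.
$$
Since $\mu^m\ge\la^{R\delta N}=\la^{rN}$ and $\la^N\omega=\la^{-\sigma N}$, Lemma \ref{norms} gives
$$
\|\xi_0\|_{C^r}\le C\,\la^{-(\a+r)N}\,\la^{r(1+\sigma)N}=C\,\la^{(r\sigma-\a)N}
$$
and
$$
\|\xi_N\|_{C^r}\le C\,N^r\,\la^{(r\sigma-\a')N}.
$$
Both bounds tend to $0$ by \eqref{alpha} and \eqref{eps}. Thus $S_N\circ f\circ S_N^{-1}\to f$ in $C^r$.

\vskip.1cm
{\it Proof of (ii).} Let $p=r/(d-1)=r/(s+1)$. Since $\sigma>1/s$, we have $p(1+\sigma)\le r\sigma$. So Lemma \ref{norms} gives
$$
\|\xi_0+\dots+\xi_{N-1}\|_{C^p}\le C\,N^{p+1}\la^{-\a'N}\omega^{-p}\le C\,N^{p+1}\la^{(r\sigma-\a')N}\to0.
$$
Hence $S_N\to\Id$ uniformly, and in $C^p$ if $p\ge1$.

\vskip.1cm
{\it Proof of (iii).} By disjointness of the supports, on $f^mD$ we have
$$
S_N=\exp\xi_m=f^m\circ\exp\xi_0\circ f^{-m}.
$$
For $|u|\le1$ consider the point $x(u)=(0,\ \la^{-m}v+u\omega,\ 0)\in D$. For large $N$ the field $\zeta$ equals $e_1$ on the segment from $0$ to $ae_1$, and hence
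$$
(\exp\xi_0)(x(u))=x(u)+a\,b(u)\,e_1.
$$
Recall that $\mu^ma=\la^{-\a N}\le\rho_0$ and $v+\la^m\omega\le\rho_0$. So the first $m$ iterates of both $x(u)$ and $x(u)+ab(u)e_1$ are given by Lemma \ref{diffeo}(ii). We obtain
$$
S_N(0,\ v+u\la^m\omega,\ 0)=\big(\la^{-\a N}b(u),\ v+u\la^m\omega,\ 0\big).
$$
Thus on a segment parallel to the $y$ axis, the $t$ component of $S_N-\Id$ is the fixed bump function $b$, rescaled to height $\la^{-\a N}$ and width $\la^m\omega$. Using $m\le\delta N+1$ we conclude that
$$
\|S_N-\Id\|_{C^\b}\ge c\,\la^{-\a N}(\la^m\omega)^{-\b}\ge c\,\la^{-\b}\,\la^{(\b(1+\sigma-\delta)-\a)N}.
$$
This tends to infinity by \eqref{alpha}, which completes the proof of Proposition \ref{key}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proofs of Theorems \ref{main}, \ref{volume}, \ref{borel}, and \ref{bootstrap}}\label{theorems proof}

\subsection{The closure of the smooth conjugacy class}
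Let $d$, $r$, $\b$, $f$, and $S_N$ be as in Proposition \ref{key}. Let $\G$ be the group of $C^\infty$ diffeomorphisms of $\T^d$ homotopic to the identity; in case (b) we take only the volume-preserving ones.

Let $\mathcal A$ be the space of $C^r$ Anosov diffeomorphisms of $\T^d$ with the $C^r$ topology. If $r<d-1$, let $\mathcal H$ be the space of homeomorphisms of $\T^d$ with the uniform topology. If $r\ge d-1$, let $\mathcal H$ be the space of $C^{r/(d-1)}$ diffeomorphisms with the $C^{r/(d-1)}$ topology. The spaces $\mathcal A$ and $\mathcal H$ are completely metrizable, and $\G$ acts on $\mathcal A\times\mathcal H$ by the homeomorphisms
$$
(g,h)\mapsto(SgS^{-1},\,Sh),\qquad S\in\G.
$$
We denote by $\X$ the closure of the orbit of $(f,\Id)$, that is, of the set of points
$$
P_S=(SfS^{-1},\,S),\qquad S\in\G.
$$
The space $\X$ is completely metrizable, and hence its residual subsets are dense. It is separable, since $\G$ is separable in the $C^\infty$ topology and $S\mapsto P_S$ is continuous. For every $(g,h)\in\X$ we have $h\circ f=g\circ h$, the linear part of $g$ is $L$, and in case (b) the map $g$ preserves volume.

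Parts (i) and (ii) of Proposition \ref{key} say that $P_{S_N}\to P_{\Id}$. Applying the action we obtain
\begin{equation}\label{approx}
P_{SS_N}\to P_S\qquad\text{for every } S\in\G.
\end{equation}

We call a homeomorphism $\varphi$ of $\T^d$ {\em regular} if it is bi-Lipschitz, in the case $\b<1$, or a $C^\b$ diffeomorphism, in the case $\b>1$. For a regular $\varphi$ we denote by $[\varphi]$ the maximum of the Lipschitz constants of $\varphi^{\pm1}$ in the first case, and of the $C^{\b-1}$ norms of $D\varphi^{\pm1}$ in the second. For other homeomorphisms we set $[\varphi]=\infty$.

Since $\b$ is not an integer, the sets $\{[\varphi]\le k\}$ are closed in the group of homeomorphisms. Also, $[\varphi_1\varphi_2]$ is bounded in terms of $[\varphi_1]$ and $[\varphi_2]$. By parts (ii) and (iii) of Proposition \ref{key},
\begin{equation}\label{unbounded}
[S_N]\to\infty.
\end{equation}

\begin{lemma}\label{residual}
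For all $(g,h)$ in a residual subset of $\X$ the following hold:
\begin{itemize}
\item[{\bf (i)}] $f$ and $g$ have the same periodic data with respect to $h$;
\item[{\bf (ii)}] there is no regular conjugacy between $f$ and $g$;
\item[{\bf (iii)}] if $\b<1$, then $h$ is not $\b$-H\"older.
\end{itemize}
Further, the pairs $((g_1,h_1),(g_2,h_2))$ for which there is a regular conjugacy between $g_1$ and $g_2$ form a meager $F_\sigma$ subset of $\X\times\X$.
\end{lemma}

\begin{proof}
(i) We fix a periodic point $p=f^np$ and let $\mathcal C$ be the conjugacy class of the matrix $D_pf^n$. The map $(g,h)\mapsto D_{h(p)}g^n$ is continuous on $\X$ and sends each $P_S$ to $\mathcal C$. Hence it sends $\X$ to the closure of $\mathcal C$.

The class $\mathcal C$ is open in its closure. Indeed, all matrices $A$ in the closure have the same characteristic polynomial, and $\mathcal C$ is the subset on which the ranks of $(A-\varrho\,\Id)^j$ are maximal for all eigenvalues $\varrho$ and all $j\le d$. So the set of $(g,h)$ with $D_{h(p)}g^n\in\mathcal C$ is open in $\X$, and it is dense since it contains all $P_S$. We intersect these sets over the countably many periodic points of $f$.

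\vskip.1cm
(ii) Let $Z$ be the group of homeomorphisms commuting with $f$. Every homeomorphism commuting with a hyperbolic toral automorphism is affine \cite{Wa}, and only countably many affine maps commute with $L$. Since $f$ is topologically conjugate to $L$, the group $Z$ is countable. For $(g,h)\in\X$, every conjugacy from $f$ to $g$ has the form $h\varphi$ with $\varphi\in Z$. So it suffices to show that for each $\varphi\in Z$ and each integer $k$ the closed set
$$
\X_{\varphi,k}=\{\,(g,h)\in\X:\ [h\varphi]\le k\,\}
$$
has empty interior. Otherwise its interior contains some $P_S$. Then $S\varphi$ is regular, and hence so is $\varphi$. By \eqref{approx} we have $[SS_N\varphi]\le k$ for all large $N$. Since $S_N=S^{-1}(SS_N\varphi)\varphi^{-1}$, the sequence $[S_N]$ is bounded. This contradicts \eqref{unbounded}.

\vskip.1cm
(iii) The set of $(g,h)$ such that $h$ is $\b$-H\"older with constant at most $k$ is closed. If its interior contained some $P_S$, then by \eqref{approx} the $\b$-H\"older constants of $SS_N$ would be bounded, and hence so would those of $S_N$. This contradicts parts (ii) and (iii) of Proposition \ref{key}.

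\vskip.1cm
For the last statement, every conjugacy from $g_1$ to $g_2$ has the form $h_2\varphi h_1^{-1}$ with $\varphi\in Z$. So the set in question is the countable union of the closed sets $\{[h_2\varphi h_1^{-1}]\le k\}$. Suppose that the interior of one of them contains a point $(P_{S'},P_S)$. Then, as in (ii), $\varphi$ is regular and $[SS_N\varphi (S')^{-1}]\le k$ for all large $N$. This again contradicts \eqref{unbounded}.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{volume}}
For Theorem \ref{main} we take any $\b$ with $\frac r{d-1}<\b<1$ and use case (a) of Proposition \ref{key}. For Theorem \ref{volume} we use case (b). In both cases $\b<1$, so regular means bi-Lipschitz. Any point $(g,h)$ of the residual set in Lemma \ref{residual} has the required properties, and there are such points arbitrarily close to $(f,\Id)$. \qed

\subsection{Proof of Theorem \ref{borel}}
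We take $\X$ as in the proof of Theorem \ref{main}. We use the topological zero-one law \cite[Theorem 8.46]{Ke}: if a group acts by homeomorphisms on a Polish space and has a dense orbit, then every invariant Borel set is either meager or residual.

For each $U$ in a countable base of the target space of $I$, the set
$$
\{\,(g,h)\in\X:\ I(g)\in U\,\}
$$
is Borel and $\G$-invariant. So either this set or its complement is residual. Intersecting over all $U$, we obtain a residual subset of $\X$ on which $I(g)$ is constant.

Now consider the equivalence relation on $\X$ given by bi-Lipschitz conjugacy of the first components. By Lemma \ref{residual} it is a meager Borel subset of $\X\times\X$. By the Kuratowski--Ulam theorem \cite[Theorem 8.41]{Ke}, the equivalence class of $(g,h)$ is therefore meager for a residual set of $(g,h)$.

Let $\mathcal R$ be the intersection of these two residual sets with the residual set of Lemma \ref{residual}. Every class that meets $\mathcal R$ is meager, so $\mathcal R$ meets uncountably many classes. We choose one point $(g,h)\in\mathcal R$ in each of them. The resulting diffeomorphisms $g$ have linear part $L$, the same periodic data as $f$, and the same value of $I$, and no two of them are bi-Lipschitz conjugate. \qed

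\subsection{Proof of Theorem \ref{bootstrap}}
Decreasing $\b$ if necessary, we may assume that it is not an integer and still satisfies $\b>\frac r{d-1}\ge1$. We use case (a) of Proposition \ref{key}. Now regular homeomorphisms are $C^\b$ diffeomorphisms, and for every $(g,h)\in\X$ the conjugacy $h$ is a $C^{r/(d-1)}$ diffeomorphism by the definition of $\mathcal H$. By Lemma \ref{residual}(ii), there are points $(g,h)$ arbitrarily close to $(f,\Id)$ for which no conjugacy between $f$ and $g$ is a $C^\b$ diffeomorphism. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{thebibliography}{KSW}

\bibitem[AK]{AK} D. Anosov and A. Katok. {\em New examples in smooth ergodic theory. Ergodic diffeomorphisms.} Trans. Moscow Math. Soc. 23 (1970), 1--35.

\bibitem[BV]{BV} C. Bocker-Neto and M. Viana. {\em Continuity of Lyapunov exponents for random two-dimensional matrices.} Ergodic Theory Dynam. Systems 37 (2017), 1413--1442.

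\bibitem[D]{D} J. DeWitt. {\em Periodic data rigidity of Anosov automorphisms with Jordan blocks.} arXiv:2210.16702.

\bibitem[DG]{DG} J. DeWitt and A. Gogolev. {\em Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms.} Geom. Funct. Anal. 34 (2024), 1370--1398.

\bibitem[F]{F} J. Franks. {\em Anosov diffeomorphisms on tori.} Trans. Amer. Math. Soc. 145 (1969), 117--124.

\bibitem[G]{G} A. Gogolev. {\em Smooth conjugacy of Anosov diffeomorphisms on higher-dimensional tori.} J. Mod. Dyn. 2 (2008), 645--700.

\bibitem[GG]{GG} A. Gogolev and M. Guysinsky. {\em $C^1$-differentiable conjugacy of Anosov diffeomorphisms on three dimensional torus.} Discrete Contin. Dyn. Syst. 22 (2008), 183--200.

\bibitem[GKS]{GKS} A. Gogolev, B. Kalinin, and V. Sadovskaya. {\em Local rigidity for Anosov automorphisms.} Math. Res. Lett. 18 (2011), 843--858.

\bibitem[GRH]{GRH} A. Gogolev and F. Rodriguez Hertz. {\em Smooth rigidity for very non-algebraic Anosov diffeomorphisms of codimension one.} arXiv:2105.10539.

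\bibitem[KS]{KS} B. Kalinin and V. Sadovskaya. {\em Periodic data rigidity for cocycles and hyperbolic automorphisms.} arXiv:2604.13401.

\bibitem[KSW]{KSW} B. Kalinin, V. Sadovskaya, and Z. J. Wang. {\em Global smooth rigidity for toral automorphisms.} arXiv:2407.13877.

\bibitem[KH]{KH} A. Katok and B. Hasselblatt. {\em Introduction to the modern theory of dynamical systems.} Cambridge University Press, 1995.

\bibitem[Ke]{Ke} A. Kechris. {\em Classical descriptive set theory.} Graduate Texts in Mathematics 156, Springer, 1995.

\bibitem[L]{L} R. de la Llave. {\em Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems.} Comm. Math. Phys. 150 (1992), 289--320.

\bibitem[LM]{LM} R. de la Llave and R. Moriy\'on. {\em Invariants for smooth conjugacy of hyperbolic dynamical systems IV.} Comm. Math. Phys. 116 (1988), 185--192.

\bibitem[M]{M} A. Manning. {\em There are no new Anosov diffeomorphisms on tori.} Amer. J. Math. 96 (1974), 422--429.

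\bibitem[MP]{MP} J. Marshall Reber and S. Pavez-Molina. {\em Local smooth rigidity of Anosov diffeomorphisms in $\T^3$.} arXiv:2603.29155.

\bibitem[Wa]{Wa} P. Walters. {\em Conjugacy properties of affine transformations of nilmanifolds.} Math. Systems Theory 4 (1970), 327--333.

\bibitem[W]{W} Z. J. Wang. {\em Global periodic-data rigidity for irreducible toral automorphisms.} arXiv:2606.29603.

\end{thebibliography}

\end{document}
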